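\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cb}{\overline{\chi}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{A sub-Weyl bound for Dirichlet $L$-functions to moduli with one suitable factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\chi$ be a primitive Dirichlet character to a squarefree modulus $q$. We prove that
$$L(\tfrac12,\chi)\ll_\epsilon q^{\frac16-\frac{\eta}{32}+\epsilon}$$
whenever $q$ has a divisor between $q^{\frac5{21}+\eta}$ and $q^{\frac13-\eta}$. No smoothness is required, so $q$ may be a product of two primes. A divisor close to $q^{\frac{21}{73}}$ gives the exponent $\frac{12}{73}$, which lies beyond the reach of van der Corput's exponent pairs.
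\end{abstract}

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character modulo $q$. The size of $L(\frac12,\chi)$ is governed by the sums
$$S=S(N)=\sum_n\chi(n)w\left(\frac nN\right)$$
with $N$ up to about $\sqrt q$. Here $w$ is a smooth function, supported on $[1,2]$, with $w^{(j)}\ll_j1$. A bound $S\ll\sqrt Nq^\theta$ gives $L(\frac12,\chi)\ll_\epsilon q^{\theta+\epsilon}$, and one expects every $\theta>0$ to be admissible.

Burgess \cite{burgess} obtained the exponent $\frac3{16}$ for all $q$. The Weyl exponent $\frac16$ was reached by Heath-Brown \cite{hb} when $q$ has a divisor close to $q^{\frac13}$, by Conrey and Iwaniec \cite{ci} for real characters, and by Petrow and Young \cite{py1,py2} in general. For arbitrary moduli this is where the problem stands. The zero-free half-plane $\Re s>\frac78$ announced in \cite{oai} leads, by convexity, only to the exponent $\frac3{16}$.

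To go below $\frac16$ it has been necessary to split $q$ into many pieces. Mili\'cevi\'c \cite{mil} obtained the exponent $0.1645\ldots$ for high powers of a fixed prime. Irving \cite{irving} treated squarefree $q$ which are $q^\delta$-smooth, meaning that no prime factor exceeds $q^\delta$, and obtained $\frac{27}{164}+O(\delta)$. For small $\delta$ this was reduced to $0.164511$ by Wu and Xi \cite{wx}. All three papers use arithmetic versions of van der Corput's method, in which each differencing step consumes a factor of the modulus. The exponent pairs generated by the $A$ and $B$ processes cannot give less than Rankin's exponent $0.16451\ldots$, see \cite[Chapter 5]{gk}.

We will show, by a different method, that one factor is enough to pass the Weyl exponent, and that its size may vary over a wide range. For a divisor $q_1$ of $q$ and an integer $r\geq3$ put
$$B_r=q^{\frac{r+2}{8r+8}}q_1^{\frac{r-2}{8r+8}}+q^{\frac3{16}}q_1^{-\frac{2r+1}{32r-16}}.$$
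Thus
\begin{equation}\label{B34}
B_3=q^{\frac5{32}}q_1^{\frac1{32}}+q^{\frac3{16}}q_1^{-\frac7{80}},\qquad
B_4=q^{\frac3{20}}q_1^{\frac1{20}}+q^{\frac3{16}}q_1^{-\frac9{112}}.
\end{equation}

\begin{thm}\label{charthm}
Let $\chi$ be a primitive character to a squarefree modulus $q>1$, let $q_1\leq q^{\frac13}$ be a divisor of $q$ and let $r\geq3$. For $1\leq N\leq q$ and $\epsilon>0$ we have
$$S\ll_{\epsilon,r}q^\epsilon\sqrt N\left(1+\frac{N^2}q\right)^{\frac14}B_r.$$
\end{thm}

\begin{thm}\label{Lthm}
Under the same hypotheses $L(\frac12,\chi)\ll_{\epsilon,r}q^\epsilon B_r$. In particular, if $\eta>0$ and $q$ has a divisor in $[q^{\frac5{21}+\eta},q^{\frac13-\eta}]$ then
$$L(\tfrac12,\chi)\ll_\epsilon q^{\frac16-\frac\eta{32}+\epsilon}.$$
\end{thm}

Both $q_1$ and $q/q_1$ may be prime, and the latter may be almost as large as $q^{\frac{16}{21}}$. We know of no earlier sub-Weyl bound for a prescribed modulus which is a product of two primes. The theorem also improves on the results of \cite{irving,wx} for smooth moduli, since $\frac{12}{73}=0.16438\ldots$.

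\begin{cor}\label{smooth}
Let $\chi$ be a primitive character to a squarefree modulus $q>1$.
\begin{enumerate}
\item Let $0\leq\delta\leq\frac1{25}$. If $q$ has a divisor in $[q^{\frac{21}{73}},q^{\frac{21}{73}+\delta}]$, for example if $q$ is $q^\delta$-smooth, then
$$L(\tfrac12,\chi)\ll_\epsilon q^{\frac{12}{73}+\frac\delta{20}+\epsilon}.$$
\item For every $\delta<\frac19$ there is a $\theta<\frac16$ such that $L(\frac12,\chi)\ll_\delta q^\theta$ whenever $q$ is $q^\delta$-smooth.
\end{enumerate}
\end{cor}

We now outline the proof. Write $q=q_0q_1$ and regard $|S|^2$ as a sum over $\Z^2$. We cover $\Z^2$ by its sublattices of index $q_1\ell$, where $\ell$ runs over primes of size $P$, and apply Cauchy's inequality. This produces complete sums modulo $q_0$ indexed by integer matrices with
$$ad-bc=q_1^2\ell\ell'.$$
For $N\leq\sqrt q$, Weil's bound for each of them would give
\begin{equation}\label{classical}
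\frac{|S|^4}{N^2}\ll q^\epsilon\left(\frac{q_0}P+q_0^{\frac12}q_1P\right).
\end{equation}
So far this is an elementary form of the amplified second moment of Bykovskii \cite{byk}, Blomer and Harcos \cite{bh} and Fouvry, Kowalski and Michel \cite{fkm1}. A factorisation of the modulus is used in a similar way by Lin and Michel \cite{lm}. No choice of $q_1$ and $P\geq1$ brings the right side of (\ref{classical}) below $q^{\frac23}$, which corresponds to the Weyl exponent.

Our main task is to recover almost all of the factor $P$ in the second term. Apart from harmless factors, the complete sum depends only on $m=ad$ and $n=bc$. Since $m\equiv n\pmod{q_1^2}$, we are left with a bilinear form whose matrix breaks into many blocks, each with only $O(P^2)$ rows. We estimate their norms by the trace method, as one does for random matrices \cite{fk}. The average over the blocks takes the place of an expectation, and Deligne's theorem supplies the independence, in the manner of \cite{fkm2}. For $P$ up to a small power of $q$, the $2r$-th moment replaces $P$ by $P^{\frac1r}$. This takes us past the Weyl exponent as soon as $r\geq3$. The trace method has been applied to bilinear forms with Kloosterman sums by Pascadi \cite{pascadi}. We also mention that Holowinsky, Munshi, Sharma and Streipel \cite{hmss} have passed the Weyl exponent for $\mathrm{GL}_2$ in the $t$-aspect, using a delta method.

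The method has its limits. It gives no improvement on \cite{py1} when $q$ is a prime or a product of two primes of equal size. Moreover, unlike the estimate of \cite{irving}, Theorem \ref{charthm} does not apply to arbitrary translates of the interval of summation.

From now on we fix $r\geq3$ and a small $\epsilon>0$, and assume that $q$ is large. Implied constants may depend on $r$, $\epsilon$ and the bounds for the derivatives of $w$. We write $A\lesssim B$ if $|A|\ll q^{C\epsilon}B$ for some $C$ depending at most on $r$. We put $e(x)=e^{2\pi ix}$ and $e_s(x)=e(x/s)$. For $s\mid q$ we denote by $\chi_s$ the component of $\chi$ modulo $s$, and we will often use the bound
\begin{equation}\label{gcd}
\sum_{0<|h|\leq H}(h,s)\leq2H\tau(s)\lesssim H.
\end{equation}

\section{Amplification}

For $s\mid q$ and a column vector $x=(x_1,x_2)^T$ we write
$$\chi_s[x]=\chi_s(x_1)\cb_s(x_2).$$
This is unchanged if $x$ is multiplied by a unit modulo $s$, so it defines a function on $\PP^1(\Z/s\Z)$. If $g$ is an integer matrix with $(\det g,s)=1$ we let
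$$C_s(g)=\sum_{x\in\PP^1(\Z/s\Z)}\chi_s[gx]\overline{\chi_s[x]}=\prod_{p\mid s}C_p(g).$$
This too is unchanged if $g$ is multiplied by a unit. The entries of a matrix called $g$ will always be denoted by $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$.

Let $q=q_0q_1$ and $q^\epsilon\leq P\leq q$. Let $\mathcal P$ be the set of primes in $(P,2P]$ which do not divide $q$, so that $|\mathcal P|\gg P/\log q$. Suppose that $\ell\in\mathcal P$. A lattice $\Lambda\subseteq\Z^2$ of index $q_1\ell$ reduces to a line $\Lambda_p\in\PP^1(\F_p)$ modulo each prime $p\mid q_1\ell$, and every collection of lines arises from exactly one lattice. We put
$$\psi(\Lambda)=\prod_{p\mid q_1}\chi_p[\Lambda_p].$$
Let $\mathcal M$ be the set of integer matrices with determinant $q_1\ell$ for some $\ell\in\mathcal P$, and let $\Gamma=\SL_2(\Z)$. Our lattices are then the $\gamma\Z^2$ with $\gamma\in\mathcal M/\Gamma$, and we write $\psi(\gamma)=\psi(\gamma\Z^2)$.

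Let $G=\mathrm{GL}_2^+(\R)$, with a fixed Haar measure $dh$. Choose a smooth function $\vartheta\geq0$ on $G$, of integral $1$, which is supported within distance $q^{-\epsilon}$ of the identity and whose derivatives of order $j$ are $O_j(q^{(4+j)\epsilon})$. With $\Delta=\sqrt{q_1P}$ we define
$$F(h,x)=\sum_{\gamma\in\mathcal M}\psi(\gamma)\vartheta\left(\frac{\gamma h}\Delta\right)\chi_{q_0}[\gamma x].$$
We have $F(\sigma h,\sigma x)=F(h,x)$ for $\sigma\in\Gamma$, so we may set
$$Q=\int_{\Gamma\backslash G}\sum_{x\in\PP^1(\Z/q_0\Z)}|F(h,x)|^2\,dh.$$

\begin{lem}\label{amp}
For $1\leq N\leq q$ we have
$$|S|^4\lesssim N^2\left(1+\frac{N^2}q\right)\left(1+\frac Q{q_1P^3}\right).$$
\end{lem}

\begin{proof}
Put $W(\by)=w(y_1)\overline{w(y_2)}$, so that
$$|S(N)|^2=\sum_{\bn\in\Z^2}\chi_q[\bn]W(\bn/N).$$
A nonzero vector modulo $p$ lies on one line, while the zero vector lies on all $p+1$ of them. For $p\mid q_1$ the sum of $\chi_p[x]$ over all lines vanishes. Therefore
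$$\sum_{\substack{\Lambda\ni\bn\\ {[\Z^2:\Lambda]=q_1\ell}}}\psi(\Lambda)=\chi_{q_1}[\bn]\left(1+\ell\,1_{\ell\mid\bn}\right).$$
It follows that
$$\sum_{[\Z^2:\Lambda]=q_1\ell}\psi(\Lambda)\sum_{\bn\in\Lambda}\chi_{q_0}[\bn]W(\bn/N)=|S(N)|^2+\ell|S(N/\ell)|^2.$$
We discard the last term, which is nonnegative, and sum over $\ell$ to get
\begin{equation}\label{cover}
|\mathcal P||S|^2\leq\sum_{\gamma\in\mathcal M/\Gamma}\psi(\gamma)\sum_{\bu\in\Z^2}\chi_{q_0}[\gamma\bu]W(\gamma\bu/N).
\end{equation}

Next we approximate $W$ by a convolution. Let
$$\mathcal Kf(\by)=\int_G\vartheta(h)f(h^{-1}\by)\,dh.$$
For $f$ supported in a fixed compact set we have $\|(1-\mathcal K)f\|_{C^j}\ll_jq^{-\epsilon}\|f\|_{C^{j+1}}$. Taking $J=\lceil10/\epsilon\rceil$ and $\phi=\sum_{0\leq j<J}(1-\mathcal K)^jW$ we obtain
$$W-\mathcal K\phi=(1-\mathcal K)^JW\ll q^{-10}.$$
Moreover $\phi\ll1$, and all of these functions are supported in $1\leq|\by|\leq3$. We may therefore replace $W$ by $\mathcal K\phi$ in (\ref{cover}), with an error $O(1)$.

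Put $U=N/\Delta$. The substitution $h\mapsto\gamma h/\Delta$ gives
$$\mathcal K\phi(\gamma\bu/N)=\int_G\vartheta\left(\frac{\gamma h}\Delta\right)\phi(h^{-1}\bu/U)\,dh.$$
We split $G$ into the translates of a fundamental domain by $\sigma\in\Gamma$, and replace $\bu$ by $\sigma\bu$ on each of them. The products $\gamma\sigma$ run once through $\mathcal M$, so
$$|\mathcal P||S|^2\leq\left|\int_{\Gamma\backslash G}\sum_{\bu\in\Z^2}\phi(h^{-1}\bu/U)F(h,\bu)\,dh\right|+O(1).$$
The integrand is supported on the set $\Omega\subseteq\Gamma\backslash G$ where $\frac14\leq\det h\leq2$. Write $\bu=j\bv$ with $j\geq1$ and $\bv$ primitive. A nonzero term has $0<|\gamma\bu|\ll N$ for some $\gamma\in\mathcal M$, and hence $j\ll N$. Since $|F(h,j\bv)|\leq|F(h,\bv)|$ we have
\begin{equation}\label{precauchy}
|\mathcal P||S|^2\ll1+\sum_{j\ll N}\int_\Omega\sum_{\substack{\bv\text{ primitive}\\|h^{-1}\bv|\leq3U/j}}|F(h,\bv)|\,dh.
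\end{equation}

By Siegel's mean value theorem \cite{siegel}, the average number of nonzero points of a unimodular lattice in a disc is the area of the disc. The integral over $\Omega$ of the number of vectors $\bv$ in (\ref{precauchy}) is therefore $O(U^2/j^2)$. For fixed $h$ these vectors lie in an ellipse of area $O(U^2)$ centred at the origin. Those with a given image in $\PP^1(\Z/q_0\Z)$ belong to a lattice of index $q_0$. If they are all proportional then there are at most two of them, and otherwise Pick's theorem shows that there are $O(U^2/q_0)$. Cauchy's inequality now gives
$$|\mathcal P||S|^2\ll1+\sum_{j\ll N}\frac Uj\left(1+\frac{U^2}{q_0}\right)^{\frac12}Q^{\frac12}.$$
The lemma follows, since $U^2=N^2/(q_1P)$.
\end{proof}

We now express $Q$ as a sum over integer matrices. Let
$$\kappa(g)=\int_G\vartheta(gh)\vartheta(h)\,dh.$$
This is supported within distance $O(q^{-\epsilon})$ of the identity, and its derivatives satisfy the same bounds as those of $\vartheta$.

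\begin{lem}\label{Qformula}
We have
$$Q=\sum_{D\mid q_1}\big(Q_1(D)+Q_2(D)\big),$$
where, with $s=q/D$ and with $g$ running over integer matrices,
\begin{align*}
Q_1(D)&=\sum_{\ell,\ell'\in\mathcal P}\ \sum_{\det g=D^2\ell\ell'}\kappa\left(\frac g{D\ell'}\right)\chi_D(-a)\cb_D(d)C_s(g),\\
Q_2(D)&=\sum_{\ell\in\mathcal P}\ell\sum_{\det g=D^2}\kappa\left(\frac gD\right)\chi_D(-a)\cb_D(d)C_s(g).
\end{align*}
\end{lem}

\begin{proof}
Opening the square and unfolding the integral gives
$$Q=\sum_{\gamma'\in\mathcal M/\Gamma}\ \sum_{\gamma\in\mathcal M}\psi(\gamma)\overline{\psi(\gamma')}\,\kappa(\gamma\gamma'^{-1})\,C_{q_0}(\gamma\adj\gamma').$$
Suppose that $\det\gamma=q_1\ell$ and $\det\gamma'=q_1\ell'$. We put $\Lambda=\gamma\Z^2$ and $\Lambda'=\gamma'\Z^2$, and replace the variable $\gamma$ by
$$g=\gamma\adj\gamma'=q_1\ell'\gamma\gamma'^{-1}.$$
An integer matrix $g$ of determinant $q_1^2\ell\ell'$ arises in this way precisely when $g\gamma'\equiv0\pmod{q_1\ell'}$. Equivalently, $\Lambda'_p$ must lie in the kernel of $g$ modulo $p$ for every $p\mid q_1\ell'$. We fix $g$ and sum $\psi(\Lambda)\overline{\psi(\Lambda')}$ over these $\Lambda'$, one prime at a time.

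Suppose that $p\mid q_1$ and $p\nmid g$. Then $g\equiv(x_1,x_2)^T(y_1,y_2)$ has rank one modulo $p$. The line $\Lambda'_p$ is its kernel $(y_2:-y_1)$. The line $\Lambda_p$ contains its image, so it is $(x_1:x_2)$. The contribution of $p$ is thus
$$\chi_p(x_1)\cb_p(x_2)\cb_p(y_2)\chi_p(-y_1)=\chi_p(-a)\cb_p(d).$$

Suppose that $p\mid q_1$ and $p\mid g$. Then $g/p$ is invertible modulo $p$, the line $\Lambda'_p$ is arbitrary and $\Lambda_p=(g/p)\Lambda'_p$. The contribution of $p$ is $C_p(g/p)$.

Finally, there are $1+\ell'\,1_{\ell'\mid g}$ choices for $\Lambda'_{\ell'}$, and $\ell'\mid g$ forces $\ell=\ell'$.

Let $D$ be the product of the primes $p\mid q_1$ with $p\nmid g$. We divide $g$ by $q_1/D$, and also by $\ell'$ in the term containing $1_{\ell'\mid g}$. The condition that $p\nmid g$ for $p\mid D$ may then be dropped, since $\chi_D(a)=0$ when it fails. This gives the stated formula.
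\end{proof}

\section{Complete Sums}

In this section $p$ is a prime factor of $q$ and we abbreviate the nontrivial character $\chi_p$ to $\chi$. For $z\in\F_p$ let
$$\Phi_p(z)=\frac1{\sqrt p}\sum_{y\in\F_p}\chi(y+1)\cb(y)\cb(zy+1).$$
Then $\Phi_p(0)=-p^{-\frac12}$ and $\Phi_p(1)=-\chi(-1)p^{-\frac12}$, and Weil's bound gives $|\Phi_p(z)|\leq2$ for all $z$. We put $\Phi_p(m,n)=\Phi_p(n/m)$ if $p\nmid m$ and $\Phi_p(m,n)=0$ if $p\mid m$. For $s\mid q$ we let
$$\Phi_s(m,n)=\prod_{p\mid s}\Phi_p(m,n).$$

\subsection{The Correlation Sum}

The next lemma shows that the diagonal and off-diagonal entries of $g$ interact in $C_p(g)$ only through the products $ad$ and $bc$.

\begin{lem}\label{structure}
If $p\nmid\det g$ then
$$\frac{C_p(g)}{\sqrt p}=\chi(a)\cb(d)\lambda_p(b,c)\Phi_p(ad,bc)+A_p^+(a,d)\chi(bc)+A_p^-(a,d)\cb(bc).$$
Here $\lambda_p(b,c)$ is $1-p$ if $p\mid(b,c)$ and $1$ otherwise. The functions $A_p^\pm$ vanish unless $p\mid ad$, and $|A_p^\pm(a,d)|\leq(p,a,d)^{\frac12}$.
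\end{lem}

\begin{proof}
By definition
$$C_p(g)=\sum_{x\in\F_p}\chi(ax+b)\cb(cx+d)\cb(x).$$
Suppose first that $p\nmid ad$. If $p\nmid b$ the formula follows from the substitution $x=by/a$. If $p\mid b$ then
$$C_p(g)=\chi(a)\sum_{x\neq0}\cb(cx+d)=-\chi(a)\cb(d)\lambda_p(b,c),$$
which agrees with the formula because $\Phi_p(0)=-p^{-\frac12}$.

Now suppose that $p\mid ad$, so that $p\nmid bc$. If $p\mid a$ the substitution $x=y/c$ gives
$$C_p(g)=\chi(bc)\sum_y\cb(y+d)\cb(y).$$
If $p\nmid a$ and $p\mid d$ the substitution $x=by$ gives
$$C_p(g)=\cb(bc)\sum_y\chi(ay+1)\cb(y)^2.$$
These two sums define $\sqrt pA_p^+$ and $\sqrt pA_p^-$ in their respective cases, and we take $A_p^\pm=0$ elsewhere. Unless $p\mid(a,d)$ they are Jacobi sums, up to a root of unity, and so have size at most $\sqrt p$. If $p\mid(a,d)$ we use the trivial bound.
\end{proof}

We have $C_p(\adj g)=\overline{C_p(g)}$. Applying the lemma to $g=\left(\begin{smallmatrix}1&1\\z&1\end{smallmatrix}\right)$, for $z\neq1$, we deduce that $\Phi_p$ is real valued.

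\subsection{A Sum of Products}

We need the following description of $\Phi_p$, which is a special case of Katz's theory of hypergeometric sheaves.

\begin{lem}\label{sheaf}
There is a lisse sheaf $\mathcal H$ of rank $2$ on $\PP^1\setminus\{0,1,\infty\}$ over $\F_p$, tamely ramified and pure of weight $0$, with trace function $\Phi_p$. Its geometric monodromy group is $\SL_2$, and neither of the inertia groups at $0$ and $\infty$ acts by scalars.
\end{lem}

\begin{proof}
For $z\neq0$ consider the hypergeometric sum
$$H(z)=\sum_{\substack{x_1,x_2,y_1,y_2\in\F_p^\times\\x_1x_2=zy_1y_2}}e_p(x_1+x_2-y_1-y_2)\cb(y_1)\chi(y_2).$$
Putting $x_1=uy_1$ and evaluating two Gauss sums we find that
$$H(z)=\chi(-1)p\sum_{u\neq0}\chi(u-1)\cb(z/u-1)=\chi(-1)p^{\frac32}\Phi_p(z),$$
where the last step uses $u=-1/y$.

The sum $H$ is attached to the disjoint lists of characters $(1,1)$ and $(\chi,\cb)$. By \cite[Theorem 8.4.2]{katz} it is, up to sign, the trace function of a tame, geometrically irreducible, lisse sheaf of rank $2$ on $\PP^1\setminus\{0,1,\infty\}$, pure of weight $3$. The same theorem gives the local monodromy. At $0$ it is a single unipotent Jordan block. At $1$ it is a pseudoreflection of determinant $1$. At $\infty$ it has the characters $\chi$ and $\cb$, with a single Jordan block if they coincide.

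A constant twist gives $\mathcal H$. Its determinant is unramified on $\PP^1$ and hence geometrically trivial. The geometric monodromy group is therefore an irreducible algebraic subgroup of $\SL_2$ containing a nontrivial unipotent element. It contains two unipotent one-parameter subgroups with different fixed lines, and these generate $\SL_2$.
\end{proof}

\begin{lem}\label{products}
Let $(u_\nu,v_\nu)$, for $1\leq\nu\leq2r$, be pairs of elements of $\F_p$ with $u_\nu\neq v_\nu$. Suppose that some pair $(u,v)$ occurs among them an odd number of times and that $(v,u)$ does not occur. Then, for every $\xi\in\F_p$,
$$\sum_{y\in\F_p}e_p(\xi y)\prod_{\nu=1}^{2r}\Phi_p(y+u_\nu,y+v_\nu)\ll_r\sqrt p.$$
\end{lem}

\begin{proof}
Let $\mathcal U$ be the affine line with the points $-u_\nu$ and $-v_\nu$ removed. These points contribute $O_r(1)$ to the sum. Let $\mathcal H_\nu$ be the pullback of $\mathcal H$ by the automorphism $y\mapsto(y+v_\nu)/(y+u_\nu)$ of $\PP^1$. It is lisse away from $-u_\nu$, $-v_\nu$ and $\infty$. On $\mathcal U$ the summand is the trace function of
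$$\mathcal G=\mathcal L\otimes\bigotimes_\nu\mathcal H_\nu,$$
where $\mathcal L$ is the Artin--Schreier sheaf with trace function $e_p(\xi y)$.

Let $I_u$ and $I_v$ be the normal subgroups of the geometric fundamental group of $\mathcal U$ generated by the inertia groups at $-u$ and $-v$. If $(u_\nu,v_\nu)\neq(u,v)$ then $\mathcal H_\nu$ is lisse at one of these two points, so $[I_u,I_v]$ acts trivially on it. It also acts trivially on $\mathcal L$. If $(u_\nu,v_\nu)=(u,v)$ then, by Lemma \ref{sheaf}, the Zariski closures of the images of $I_u$ and $I_v$ on $\mathcal H_\nu$ are noncentral normal subgroups of $\SL_2$. They are thus both equal to $\SL_2$, and so the image of $[I_u,I_v]$ is Zariski dense as well.

It follows that $[I_u,I_v]$ acts on $\mathcal G$ through a dense subgroup of $\SL_2$, by a multiple of an odd tensor power of the standard representation. The element $-1\in\SL_2$ acts as $-1$ on such a representation, so there are no nonzero coinvariants. Hence $H^2_c(\mathcal U_{\overline\F_p},\mathcal G)=0$.

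The sheaf $\mathcal G$ has rank $4^r$ and at most $4r+1$ singularities. It is tame except possibly at $\infty$, where its Swan conductor is at most $4^r$. The Euler--Poincar\'e formula gives $\dim H^1_c\ll_r1$. By Deligne's theorem \cite{deligne} the eigenvalues of Frobenius on $H^1_c$ have modulus at most $\sqrt p$, and the trace formula completes the proof.
\end{proof}

\section{Theorem \ref{charthm}: First Steps}

The saving over (\ref{classical}) comes from the following estimate, whose proof occupies the next section. We write
$$E(s,K,X)=\left(K^{1-r}+\frac{\sqrt s}X+\frac1{\sqrt s}\right)^{\frac1{2r}}.$$

\begin{lem}\label{trilinear}
Let $s\mid q$ and let $R,K$ be positive integers with $(R,s)=1$. Suppose that $RK\leq X\leq q^5$. Let $\alpha_m$ and $\beta_n$ be complex sequences supported on $[-X,X]$. Let $\omega_k$ be supported on the integers $1\leq k\leq K$ with $(k,s)=1$, and suppose that $|\omega_k|\leq1$. Then
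$$T=\sum_{m-n=Rk}\alpha_m\beta_n\omega_k\Phi_s(m,n)\lesssim KX^{\frac16}\|\alpha\|_3\|\beta\|_2E(s,K,X).$$
\end{lem}

We first convert this into a bound for sums of $C_s(g)$.

\begin{lem}\label{detsum}
Let $s,R,K,X$ and $\omega_k$ be as in Lemma \ref{trilinear}, and let $f_1,f_2$ be functions on $\Z^2$ which are bounded by $1$. Then
$$\sum_k\omega_k\sum_{\substack{ad-bc=Rk\\0<|ad|,|bc|\leq X}}f_1(a,d)f_2(b,c)C_s(g)\lesssim\sqrt sKXE(s,K,X).$$
\end{lem}

\begin{proof}
We apply Lemma \ref{structure} at each prime $p\mid s$ and expand the product into $3^{\#\{p\mid s\}}\lesssim1$ terms. Consider one of them, and let $t$ be the product of the primes at which $A_p^+$ or $A_p^-$ is chosen. On grouping the variables according to $m=ad$ and $n=bc$, this term becomes $\sqrt s$ times a sum $T$ to modulus $s/t$, in which
$$|\alpha_m|\leq1_{t\mid m}\sum_{ad=m}(t,a,d)^{\frac12},\qquad|\beta_n|\leq\sum_{bc=n}(s,b,c)$$
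and $\alpha_0=\beta_0=0$. If $(t,a,d)=h$ and $t\mid ad$ then $th\mid ad$. The divisor bound therefore gives
$$\|\alpha\|_3^3\lesssim\sum_{h\mid t}h^{\frac32}\frac X{th}\lesssim Xt^{-\frac12},\qquad\|\beta\|_2^2\lesssim\sum_{h\mid s}h^2\frac X{h^2}\lesssim X.$$
We also have $E(s/t,K,X)\leq t^{\frac1{4r}}E(s,K,X)$. Since $\frac1{4r}\leq\frac16$, the result follows from Lemma \ref{trilinear}.
\end{proof}

\begin{lem}\label{Qbound}
For $q^\epsilon\leq P\leq q$ we have
$$1+\frac Q{q_1P^3}\lesssim\frac{q_0}P+q_0^{\frac12}q_1P^{\frac1r}+q_0^{\frac12}q_1P\left(\frac{q_0^{\frac12}}{q_1^2P^2}+q_0^{-\frac12}\right)^{\frac1{2r}}.$$
\end{lem}

\begin{proof}
We use Lemma \ref{Qformula}. Fix $D\mid q_1$ and write $q_1=Dt$, so that $s=q_0t$. By the support of $\kappa$, every matrix which occurs has $a,d>0$. Its entries have size at most $3DP$ in $Q_1(D)$ and at most $3D$ in $Q_2(D)$.

Consider first the terms with $bc=0$. Once the determinant is fixed there are $\lesssim1$ choices for $a$ and $d$. We have $(ad,s)=1$, so Lemma \ref{structure} and the value of $\Phi_p(0)$ give $|C_s(g)|\leq(s,b,c)$. By (\ref{gcd}), the contribution of these terms to $Q_1(D)+Q_2(D)$ is
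$$\lesssim P^2(s+DP)\leq qP^2+q_1P^3.$$
This is acceptable.

In the remaining terms of $Q_1(D)$ we separate the variables. Let $\rho$ be a fixed smooth function which is supported on $[\frac12,3]$ and equals $1$ on $[1,2]$. The function $(z,y)\mapsto\kappa(z/y)\rho(y)$ on $M_2(\R)\times\R=\R^5$ has bounded support, and its derivatives of order at most $6$ are $\lesssim1$. Its Fourier transform therefore has $L^1$ norm $\lesssim1$. Applying Fourier inversion at the point $(g/(DP),\ell'/P)$, we may replace $\kappa(g/(D\ell'))$ by
$$e(\xi_1a+\xi_2b+\xi_3c+\xi_4d+\xi_5\ell')$$
for some real numbers $\xi_i$. We now apply Lemma \ref{detsum} with
$$R=D^2,\qquad K=\lceil4P^2\rceil,\qquad X=9D^2P^2,\qquad\omega_k=\frac12\sum_{\substack{\ell,\ell'\in\mathcal P\\\ell\ell'=k}}e(\xi_5\ell').$$
The terms of $Q_1(D)$ with $bc\neq0$ are thus
$$\lesssim\frac{q_0^{\frac12}q_1^2P^4}{t^{\frac32}}\left(P^{2-2r}+\frac{t^{\frac52}q_0^{\frac12}}{q_1^2P^2}+(q_0t)^{-\frac12}\right)^{\frac1{2r}}.$$
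This is largest when $t=1$, and after division by $q_1P^3$ it gives the last two terms in the lemma.

We treat $Q_2(D)$ in the same way, taking $R=D^2$, $K=1$ and $X=9D^2$. Since $E(s,1,X)\ll1+\sqrt s/X$, its terms with $bc\neq0$ are
$$\lesssim P^2(\sqrt sD^2+s)\leq q_0^{\frac12}q_1^2P^2+qP^2,$$
which is also acceptable.
\end{proof}

It remains to choose $P$. Put $Z=q_0^{\frac12}/q_1$. Our assumption that $q_1\leq q^{\frac13}$ means that $Z\geq1$. Suppose that $P=q^\epsilon P_0$ with $1\leq P_0\leq Z$. Lemmas \ref{amp} and \ref{Qbound} then give
$$|S|^4\lesssim N^2\left(1+\frac{N^2}q\right)q_0\left(\frac1{P_0}+\frac{P_0^{\frac1r}}Z+\left(\frac{P_0}Z\right)^{1-\frac1r}q_0^{-\frac1{4r}}\right).$$
We take
$$P_0=\min\left(Z^{\frac r{r+1}},\ \big(Z^{r-1}q_0^{\frac14}\big)^{\frac1{2r-1}}\right).$$
This lies in $[1,Z]$ and makes $1/P_0$ the largest of the three terms. Finally,
$$q_0Z^{-\frac r{r+1}}=q^{\frac{r+2}{2r+2}}q_1^{\frac{r-2}{2r+2}},\qquad q_0\big(Z^{r-1}q_0^{\frac14}\big)^{-\frac1{2r-1}}=q^{\frac34}q_1^{-\frac{2r+1}{8r-4}},$$
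so that $q_0/P_0\leq B_r^4$. Since $\epsilon$ is arbitrary, Theorem \ref{charthm} follows from Lemma \ref{trilinear}.

\section{Proof of Lemma \ref{trilinear}}

For an integer $y$ let $M_y$ be the $2K\times K$ matrix with entries
$$M_y(i,j)=\omega_{i-j}\Phi_s(y+Ri,y+Rj),\qquad1\leq i\leq2K,\quad1\leq j\leq K.$$
A pair $(m,n)$ with $m-n=Rk$ and $1\leq k\leq K$ can be written as $(y+Ri,y+Rj)$ in exactly $K$ ways, one for each $j$. If $|n|\leq X$ then $|y|\leq2X$. Hence
$$T=\frac1K\sum_{|y|\leq2X}\sum_{i,j}\alpha_{y+Ri}M_y(i,j)\beta_{y+Rj}.$$
Writing $\|M_y\|$ for the operator norm, we deduce that
$$|T|\leq\frac1K\sum_{|y|\leq2X}a_yb_y\|M_y\|,$$
where
$$a_y=\Big(\sum_{i=1}^{2K}|\alpha_{y+Ri}|^2\Big)^{\frac12},\qquad b_y=\Big(\sum_{j=1}^K|\beta_{y+Rj}|^2\Big)^{\frac12}.$$
We have $\sum_ya_y^3\leq(2K)^{\frac32}\|\alpha\|_3^3$ and $\sum_yb_y^2\leq K\|\beta\|_2^2$. We apply H\"older's inequality with exponents $3$, $2$ and $6$, and then again to pass from the sixth moment to the $2r$-th. This gives
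$$T\ll X^{\frac16}\|\alpha\|_3\|\beta\|_2\Big(\frac1X\sum_{|y|\leq2X}\|M_y\|^{2r}\Big)^{\frac1{2r}}.$$
Since $\|M_y\|^{2r}\leq\tr(M_yM_y^*)^r$, it suffices to prove that
\begin{equation}\label{trace}
\sum_{|y|\leq2X}\tr(M_yM_y^*)^r\lesssim XK^{r+1}+K^{2r}\left(\sqrt s+\frac X{\sqrt s}\right).
\end{equation}

We expand the trace as a sum over tuples $\mathbf w=(i_1,j_1,\ldots,i_r,j_r)$. We call the $2r$ ordered pairs $(i_\nu,j_\nu)$ and $(i_{\nu+1},j_\nu)$, where $i_{r+1}=i_1$, the edges of $\mathbf w$. By the support of $\omega$ we need only consider tuples in which every edge $(i,j)$ satisfies
\begin{equation}\label{edge}
i>j,\qquad(i-j,s)=1.
\end{equation}
As $\Phi_s$ is real and $|\omega_k|\leq1$, the left side of (\ref{trace}) is at most
$$\sum_{\mathbf w}\Big|\sum_{|y|\leq2X}\Psi_{\mathbf w}(y)\Big|,\qquad\Psi_{\mathbf w}(y)=\prod_{\text{edges }(i,j)}\Phi_s(y+Ri,y+Rj).$$

Suppose first that every edge of $\mathbf w$ occurs an even number of times. There are then at most $r$ distinct edges. They form a connected graph on the set of entries of $\mathbf w$, so there are at most $r+1$ distinct entries. The number of such tuples is therefore $O(K^{r+1})$. Since $\Psi_{\mathbf w}\lesssim1$, they contribute $\lesssim XK^{r+1}$.

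For each of the other tuples we choose an edge $(i,j)$ which occurs an odd number of times. Define
$$\mu(x)=\begin{cases}(x-i,s)(x-j,s)&x\notin\{i,j\}\\1&x\in\{i,j\}.\end{cases}$$
Let $p$ be a prime factor of $s$ which does not divide $\mu(x)$ for any entry $x$ of $\mathbf w$. An entry which is congruent to $i$ or $j$ modulo $p$ must then belong to $\{i,j\}$. By (\ref{edge}), the only edges congruent to $(i,j)$ or $(j,i)$ modulo $p$ are the copies of $(i,j)$ itself. Since $p\nmid R$, Lemma \ref{products} applies at $p$. At the other prime factors of $s$ we use the trivial bound $O_r(p)$. By the Chinese Remainder Theorem, for every integer $\xi$,
$$\sum_{y\bmod s}\Psi_{\mathbf w}(y)e_s(\xi y)\lesssim\sqrt s\prod_x\mu(x)^{\frac12},$$
where $x$ runs over the $2r$ entries of $\mathbf w$. Completing the sum, as in \cite[Section 12.2]{ik}, we obtain
$$\sum_{|y|\leq2X}\Psi_{\mathbf w}(y)\lesssim\left(\sqrt s+\frac X{\sqrt s}\right)\prod_x\mu(x)^{\frac12}.$$

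There are $2r$ possible positions for the chosen edge and $O(K^2)$ possible values for $(i,j)$. When these are fixed we may sum over the other $2r-2$ entries independently. For each of them (\ref{gcd}) gives
$$\sum_{x=1}^{2K}\mu(x)^{\frac12}\leq2+\sum_{\substack{1\leq x\leq2K\\x\neq i,j}}\big((x-i,s)+(x-j,s)\big)\lesssim K.$$
These tuples therefore contribute $\lesssim K^{2r}(\sqrt s+X/\sqrt s)$. This proves (\ref{trace}), and with it Lemma \ref{trilinear} and Theorem \ref{charthm}.

\section{Proof of Theorem \ref{Lthm} and Corollary \ref{smooth}}

By the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{ik},
$$|L(\tfrac12,\chi)|\leq2\left|\sum_{n\geq1}\frac{\chi(n)}{\sqrt n}V\left(\frac n{\sqrt q}\right)\right|,$$
where $y^jV^{(j)}(y)\ll_{j,A}(1+y)^{-A}$ for all $j,A\geq0$. A smooth partition of unity splits the sum into pieces $N^{-\frac12}S(N)$, where $N$ runs over powers of $\sqrt2$. The resulting weights $w$ satisfy $w^{(j)}\ll_j1$ uniformly in $N$ and $q$. The pieces with $N<1$ or $N>q^{\frac12+\epsilon}$ contribute $O(1)$. Applying Theorem \ref{charthm} to the $O(\log q)$ other pieces gives $L(\frac12,\chi)\lesssim B_r$.

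If $q^{\frac5{21}+\eta}\leq q_1\leq q^{\frac13-\eta}$ then (\ref{B34}) shows that
$$B_3\leq q^{\frac16-\frac\eta{32}}+q^{\frac16-\frac{7\eta}{80}},$$
and Theorem \ref{Lthm} follows.

If $q^{\frac{21}{73}}\leq q_1\leq q^{\frac{21}{73}+\delta}$ with $\delta\leq\frac1{25}$ then $q_1\leq q^{\frac13}$ and
$$B_4\leq q^{\frac{12}{73}+\frac\delta{20}}+q^{\frac{12}{73}}.$$
This gives the first part of Corollary \ref{smooth}.

For the second part let $\eta=\min(\frac13-3\delta,\frac1{147})$. We multiply together the prime factors of $q$, in decreasing order, until the product $q_1$ first reaches $q^{\frac5{21}+\eta}$. If at most three primes are used then $q_1\leq q^{3\delta}$. Otherwise the last prime is at most the cube root of the product of its predecessors, so that $q_1\leq q^{\frac43(\frac5{21}+\eta)}$. In both cases $q_1\leq q^{\frac13-\eta}$, and Theorem \ref{Lthm} applies.

\begin{thebibliography}{99}

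\bibitem{bh}
V.~Blomer and G.~Harcos.
\newblock Hybrid bounds for twisted $L$-functions.
\newblock {\em J. Reine Angew. Math.}, 621:53--79, 2008.

\bibitem{burgess}
D.~A. Burgess.
\newblock On character sums and $L$-series. II.
\newblock {\em Proc. London Math. Soc. (3)}, 13:524--536, 1963.

\bibitem{byk}
V.~A. Bykovskii.
\newblock A trace formula for the scalar product of Hecke series and its applications.
\newblock {\em Zap. Nauchn. Sem. POMI}, 226:14--36, 1996.

\bibitem{ci}
J.~B. Conrey and H.~Iwaniec.
\newblock The cubic moment of central values of automorphic $L$-functions.
\newblock {\em Ann. of Math. (2)}, 151:1175--1216, 2000.

\bibitem{deligne}
P.~Deligne.
\newblock La conjecture de Weil. II.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 52:137--252, 1980.

\bibitem{fkm1}
\'E.~Fouvry, E.~Kowalski, and P.~Michel.
\newblock Algebraic twists of modular forms and Hecke orbits.
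\newblock {\em Geom. Funct. Anal.}, 25:580--657, 2015.

\bibitem{fkm2}
\'E.~Fouvry, E.~Kowalski, and P.~Michel.
\newblock A study in sums of products.
\newblock {\em Phil. Trans. R. Soc. A}, 373:20140309, 2015.

\bibitem{fk}
Z.~F\"uredi and J.~Koml\'os.
\newblock The eigenvalues of random symmetric matrices.
\newblock {\em Combinatorica}, 1:233--241, 1981.

\bibitem{gk}
S.~W. Graham and G.~Kolesnik.
\newblock {\em Van der Corput's method of exponential sums}.
\newblock Cambridge University Press, 1991.

\bibitem{hb}
D.~R. Heath-Brown.
\newblock Hybrid bounds for Dirichlet $L$-functions.
\newblock {\em Invent. Math.}, 47:149--170, 1978.

\bibitem{hmss}
R.~Holowinsky, R.~Munshi, P.~Sharma, and J.~Streipel.
\newblock Sub-Weyl bound for $GL(2)$ via trivial delta.
\newblock arXiv:2503.00656.

\bibitem{irving}
A.~J. Irving.
\newblock Estimates for character sums and Dirichlet $L$-functions to smooth moduli.
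\newblock {\em Int. Math. Res. Not. IMRN}, (15):4602--4633, 2016.

\bibitem{ik}
H.~Iwaniec and E.~Kowalski.
\newblock {\em Analytic number theory}.
\newblock American Mathematical Society, 2004.

\bibitem{katz}
N.~M. Katz.
\newblock {\em Exponential sums and differential equations}.
\newblock Annals of Mathematics Studies 124, Princeton University Press, 1990.

\bibitem{lm}
Y.~Lin and P.~Michel.
\newblock On algebraic twists with composite moduli.
\newblock arXiv:2304.08149.

\bibitem{mil}
D.~Mili\'cevi\'c.
\newblock Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli.
\newblock {\em Compos. Math.}, 152:825--875, 2016.

\bibitem{oai}
OpenAI.
\newblock The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$.
\newblock Preprint, 2026.

\bibitem{pascadi}
A.~Pascadi.
\newblock Non-abelian amplification and bilinear forms with Kloosterman sums.
\newblock arXiv:2511.08445.

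\bibitem{py1}
I.~Petrow and M.~P. Young.
\newblock The Weyl bound for Dirichlet $L$-functions of cube-free conductor.
\newblock {\em Ann. of Math. (2)}, 192:437--486, 2020.

\bibitem{py2}
I.~Petrow and M.~P. Young.
\newblock The fourth moment of Dirichlet $L$-functions along a coset and the Weyl bound.
\newblock {\em Duke Math. J.}, 172:1879--1960, 2023.

\bibitem{siegel}
C.~L. Siegel.
\newblock A mean value theorem in geometry of numbers.
\newblock {\em Ann. of Math. (2)}, 46:340--347, 1945.

\bibitem{wx}
J.~Wu and P.~Xi.
\newblock Arithmetic exponent pairs for algebraic trace functions and applications. With an appendix by W.~Sawin.
\newblock {\em Algebra Number Theory}, 15:2123--2172, 2021.

\end{thebibliography}
\end{document}
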